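\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\newcommand{\C}{\mathbb{C}}\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Global theory without exceptional frequencies]
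{Global theory without exceptional frequencies: localization and the
spectral dichotomy outside a set of infinite codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Schr\"odinger operators on $\Z$ with an analytic quasiperiodic
potential and any number of frequencies. Outside a set of potentials of
infinite codimension, we prove that positivity of the Lyapunov exponent
implies Anderson localization for all Diophantine frequency vectors
simultaneously. Thus a typical potential has no exceptional Diophantine
frequency and no exceptional coupling. There is no largeness assumption.
The proof rests on a geometric property of every analytic potential: for
most phases, a finite volume eigenfunction, seen as a measure on the torus,
is concentrated on a few parallel hyperplanes which distant parts of the
orbit cannot approach. For one frequency we also show that the potentials
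with uncountably many critical energies, for some irrational frequency, have
infinite codimension. Consequently the absence of singular continuous
spectrum conjectured and proved by Avila for typical operators holds for
every member of a typical finite dimensional family, at every Diophantine
frequency and almost every phase.
\end{abstract}


\maketitle

\section{Introduction}

The global theory of quasiperiodic Schr\"odinger operators describes the
spectral measures of a typical operator. This paper asks how much has to be
discarded under the word ``typical''. We treat the regime of positive
Lyapunov exponent with any number of frequencies, and the critical regime
with one frequency. In both cases it is enough to discard a set of potentials
which does not depend on the frequency, and which is missed altogether by
typical finite dimensional families.

\subsection{Quasiperiodic Schr\"odinger operators}

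Let $\T^d=\R^d/\Z^d$. Given an analytic potential $v:\T^d\to\R$, a frequency
$\alpha\in[0,1]^d$ and a phase $\theta\in\T^d$, define
$H_\theta=H_{\alpha,v,\theta}$ on $\ell^2(\Z)$ by
\begin{equation}
(H_\theta u)(j)=u(j+1)+u(j-1)+v(\theta+j\alpha)u(j).
\end{equation}
Its Lyapunov exponent is
\[
L(E)=\lim_{N\to\infty}\frac1N\int_{\T^d}
\ln\|A(x+(N-1)\alpha)\cdots A(x)\|\,dx,\qquad
A=\begin{pmatrix}E-v&-1\\1&0\end{pmatrix}.
\]
We write $|q|=\sum|q_i|$ for $q\in\Z^d$, and use the Euclidean norm for real
vectors. The frequency is \emph{Diophantine} if for some $c_0,b>0$
\begin{equation}\label{dc}
\dist(q\cdot\alpha,\Z)\ge c_0|q|^{-b},\qquad q\in\Z^d\smallsetminus\{0\}.
\end{equation}

The model result is Jitomirskaya's theorem \cite{J} for
$v(x)=2\lambda\cos2\pi x$. For every Diophantine $\alpha$ and almost every
$\theta$, it gives Anderson localization (pure point spectrum with
exponentially decaying eigenfunctions) as soon as the exponent is positive on
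the spectrum. The same was expected there for much more general potentials.
Bourgain and Goldstein \cite{BG} (see \cite{B} for all $d$) proved
localization from positivity of $L$ for every analytic potential, after
removing a null set of frequencies. That set depends on the potential and has
no arithmetic description. Frequencies are also removed in the finer theory
of Goldstein, Schlag and Voda \cite{GSV1}, \cite{GSV2}.

For $d=1$ this removal is now known to be unnecessary. After the large
coupling results of Eliasson \cite{E} and of Cao, Shi and Zhang \cite{CSZ},
Ge and Jitomirskaya \cite{GJ} have recently proved localization throughout
$\{L>0\}$, for every analytic potential and every Diophantine frequency.
Their proof builds on Avila's quantization of the acceleration \cite{A1},
which provides a finite number of resonant phases at each energy. For
$d\ge2$ the resonant phases fill hypersurfaces, and this structure is not
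available. We know of no published result for $d\ge2$ which obtains
localization at a prescribed frequency from positivity of the exponent alone.

\subsection{Localization at all Diophantine frequencies}

Fix $\delta>0$. Let $C^\omega_\delta$ be the Banach space of real analytic
functions on $\T^d$ which extend holomorphically to $\max|\Im z_i|<\delta$
and continuously to the closure. List the real trigonometric basis
$1,\cos2\pi q\cdot x,\sin2\pi q\cdot x$ as $(\phi_\nu)$, and let $q_\nu$ be
the mode of $\phi_\nu$. Let $\PP$ be the law of
\begin{equation}\label{w}
w=\sum_\nu a_\nu e^{-(2\pi\delta+1)|q_\nu|}\phi_\nu,
\end{equation}
where the $a_\nu$ are independent and uniform in $[-1,1]$. It is a compactly
supported probability measure on $C^\omega_\delta$.

\begin{defn}
A set $\cX\subset C^\omega_\delta$ has \emph{infinite codimension} if, for
every $s\ge1$ and every locally Lipschitz map
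$\R^s\ni t\mapsto u_t\in C^\omega_\delta$, $\PP$-almost every $w$ satisfies
\[
u_t+\lambda w\notin\cX\quad\text{for all } t\in\R^s\text{ and all }\lambda\ne0.
\]
\end{defn}

The choice $u_t=tv$ shows that, for every $v$ and almost every $w$, no
nonzero multiple of $v+w$ lies in $\cX$. So a potential which is typical in
the sense of prevalence \cite{HSY} avoids $\cX$ at all nonzero couplings.

A \emph{generalized eigenfunction} is a nonzero polynomially bounded solution
of $H_\theta u=Eu$. Let $(e_k)$ be the standard basis of $\ell^2(\Z)$. Our
main result is the following.

\begin{thm}\label{loc}
For every $d\ge1$ there is a set $\cX\subset C^\omega_\delta$ of infinite
codimension such that the following holds for every $v\notin\cX$ and every
Diophantine $\alpha$.
\begin{enumerate}
\item For all $\theta$ outside a set of Hausdorff dimension at most $d-1$,
every generalized eigenfunction of $H_{\alpha,v,\theta}$ with $L(E)>0$
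satisfies
\[
\lim_{|k|\to\infty}\frac{\ln(|u(k)|^2+|u(k+1)|^2)}{2|k|}=-L(E).
\]
In particular, $H_{\alpha,v,\theta}$ has Anderson localization on $\{L>0\}$.
\item For every compact interval $J\subset\{L>0\}$ there is $c>0$ such that,
for large $|k|$,
\[
\int_{\T^d}\sup_{\tau\in\R}
|\langle e_k,e^{-i\tau H_\theta}1_J(H_\theta)e_0\rangle|\,d\theta\le e^{-|k|^c}.
\]
\end{enumerate}
\end{thm}

The order of the quantifiers is the point of the theorem. A statement of the
form ``for each $\alpha$, almost every $v$'' tells us, about a given typical
potential, only that almost every frequency is good. That much is already
contained in \cite{BG}, \cite{B}. Here the potential is chosen first, and
then every Diophantine frequency and every coupling is allowed. For $d=1$,
part (1) is weaker than \cite{GJ}.

Varying the potential to remove resonances is an old idea; see Chan \cite{C}
and Chulaevsky \cite{Ch} for non-analytic potentials at large coupling. An
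analytic perturbation cannot be localized on the torus, and without large
coupling we do not know beforehand that eigenfunctions are localized at any
scale. The geometric result of Section \ref{geo} deals with both
difficulties.

\subsection{Critical energies}

Now let $d=1$. Let $L(E,y)$ be the Lyapunov exponent of $A(\cdot+iy)$. The
\emph{acceleration} $\frac1{2\pi}\partial_y^+L(E,0)$ is a nonnegative integer
\cite{A1}. An energy in the spectrum with $L(E)=0$ is \emph{subcritical} if
its acceleration is zero, and \emph{critical} otherwise. Avila showed in
\cite{A1} that the critical locus lies in countably many hypersurfaces, and
conjectured that a typical operator has no singular continuous spectrum. He
proved this in \cite{A2}, \cite{A3}. For each frequency a typical potential
has no critical energies, and subcritical energies carry only absolutely
continuous spectrum for almost every phase.

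In families, critical energies cannot be avoided. For any nonconstant $v$,
the top of the spectrum of $\lambda v$ is subcritical for small $\lambda$ and
has positive exponent for large $\lambda$, so it is critical somewhere in
between. We show that these energies are nevertheless too few to carry
continuous spectrum.

\begin{thm}\label{crit}
Let $d=1$. The set of $v\in C^\omega_\delta$ which have uncountably many
critical energies for some irrational $\alpha$ has infinite codimension.
\end{thm}

The set in question is not empty, since it contains $2\cos2\pi x$.

\begin{cor}\label{dich}
Let $d=1$. For every $v$ outside a set of infinite codimension, every
Diophantine $\alpha$ and almost every $\theta$, the operator
$H_{\alpha,v,\theta}$ has no singular continuous spectrum. In particular,
for a typical potential this holds at every coupling.
\end{cor}

\begin{proof}
The union of two sets of infinite codimension has infinite codimension.
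Outside the sets of Theorems \ref{loc} and \ref{crit}, and for almost every
phase, the spectral measures are pure point on $\{L>0\}$ and on the countable
critical set. They are absolutely continuous on the subcritical set by
\cite{A3}.
\end{proof}

\subsection{Further comments}

Two natural goals are not reached here. We expect that one can take
$\cX=\varnothing$ in Theorem \ref{loc}, but our method does not show this.
Also, for $d\ge2$ we say nothing about energies with $L=0$, so we do not
obtain a multifrequency version of Corollary \ref{dich}.

\subsection{Outline of the paper}

Theorem \ref{loc} follows once double resonances are shown to be rare. These
are the phases at which two distant boxes have nearly equal eigenvalues. The
derivative of an eigenvalue with respect to $v$ is the measure
$\sum_j\psi(j)^2\delta_{\theta+j\alpha}$, where $\psi$ is the eigenvector.
So we have to tell two such measures apart by a trigonometric polynomial
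whose degree is only a small power of the size of the boxes.

This is done in Section \ref{geo}, for every analytic potential. For most
phases, all the eigenvalue branches of short boxes which pass near a given
energy are tangent to each other. By a quantitative Sard lemma, the
corresponding points of the orbit lie near a few parallel hyperplanes. The
Diophantine condition then puts them exactly on such hyperplanes, and keeps
distant points of the orbit away from these hyperplanes.

In Section \ref{elim} we deduce that, if double resonances are not rare, the
potential approximately satisfies any prescribed number of independent
equations. This is so unlikely that we can sum over a fine net of frequencies
and other parameters.

Section \ref{jets}, which is independent of the previous two, proves Theorem
\ref{crit}. There the independent equations are the derivatives in the energy
of Avila's analytic continuation of the Lyapunov exponent.

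\section{Concentration of eigenfunctions on hyperplanes}\label{geo}

Throughout this section we fix $v\in C^\omega_\delta$, a frequency $\alpha$
satisfying \eqref{dc}, and a compact interval $J$ on which $L\ge\gamma>0$.

\subsection{Consequences of the positivity of the exponent}

For a finite interval $I\subset\Z$, let $H^I_x$ be the restriction of $H_x$
to $I$. Put $f_I(x,E)=\det(E-H^I_x)$ and $G^I=(H^I_x-E)^{-1}$. Up to sign,
the entries of the transfer matrices are determinants of this form. We use
three known facts.

First, $L$ is continuous in $E$ (\cite{GS1}, \cite{B}).

Second, for every $\varsigma>0$ there are $C,y_0>0$ such that
\begin{equation}\label{upper}
|f_I(z,E)|\le Ce^{|I|(L(E)+\varsigma)},\qquad E\in J,\quad|\Im z|\le y_0.
\end{equation}
This is the usual uniform upper bound, which follows from subadditivity,
unique ergodicity, the continuity of $L$ and the compactness of $J$.

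Third, we use the large deviation theorem for determinants
(\cite[Proposition 2.11]{GS2}; see \cite[Theorem 2.2]{GSV2} for the present
setting). There is $0<\sigma<1$ such that, for every $\varsigma>0$, all large
$|I|$ and all $E\in J$,
\begin{equation}\label{ldt}
\mes\{x\in\T^d:\ |f_I(x,E)|<e^{|I|(L(E)-\varsigma)}\}\le e^{-|I|^\sigma}.
\end{equation}

The next lemma is also standard \cite{GSV1}. We include the proof of the
form that we need.

\begin{lemma}\label{green}
The following hold uniformly in $E\in J$.
\begin{enumerate}
\item Let $\varsigma>0$ and let $N$ be large. If
$\dist(E,\spec H_x^{[-N,N]})\ge e^{-N^{\sigma/2}}$, then
$|G^{[-N,N]}(i,j)|\le e^{-L(E)|i-j|+\varsigma N}$ for all $i,j$.
\item If $r$ is a large integer and $|\Lambda|\ge r$, then
$\mes\{x:\dist(E,\spec H^\Lambda_x)<e^{-r}\}\le|\Lambda|e^{-r^\sigma}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $I=[I_-,I_+]$ and $i\le j$, Cramer's rule gives
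$|G^I(i,j)|=|f_{[I_-,i-1]}f_{[j+1,I_+]}/f_I|$. So by \eqref{upper},
\begin{equation}\label{cramer}
|f_I|\ge e^{|I|(L-\varsigma)}\quad\Longrightarrow\quad
|G^I(i,j)|\le C^2e^{2\varsigma|I|-L|i-j|}.
\end{equation}

(1) Let $I=[-N,N]$. The function $f_I(\cdot,E)$ has no zeros in a complex
ball of radius $ce^{-N^{\sigma/2}}$ about $x$. On this ball
$\ln C+|I|(L+\varsigma)-\ln|f_I|$ is harmonic and nonnegative. By
\eqref{ldt}, it is at most $3\varsigma|I|$ at some real point of the ball of
half the radius. By Harnack's inequality it is at most $C_d\varsigma|I|$ at
$x$. Since $\varsigma$ is arbitrary, \eqref{cramer} gives the claim.

(2) Fix a small $\varsigma$. Outside a set of the stated measure,
\eqref{cramer} applies to all intervals $I\subset\Lambda$ of length $r$. Let
$\psi$ be an eigenvector of $H^\Lambda_x$, with eigenvalue $E'$, and let
$|\psi|$ be maximal at $j$. Choose such an $I\ni j$ so that each endpoint of
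$I$ is either an endpoint of $\Lambda$ or at distance at least $r/2-1$ from
$j$. Expressing $\psi(j)$ through $G^I$, we get
\[
1\le2C^2e^{2\varsigma r-\gamma(r/2-1)}+C^2re^{2\varsigma r}|E-E'|.
\]
Hence $|E-E'|\ge e^{-r}$.
\end{proof}

\subsection{Scales}

Let $K=\lceil bd\rceil+2$, and fix an integer $M\ge\max\{K+1,10/\sigma\}$. All
scales are functions of one large integer $m$:
\begin{equation}\label{scales}
n=m^M,\quad \eps=e^{-m^5},\quad \ell=\lfloor m^\vartheta\rfloor,\quad
\rho=2e^{-\ell^{\sigma/2}},\quad \eta=e^{-\ell^{\sigma^2/4}}.
\end{equation}
Here
\[
\vartheta=\frac{\sigma_1}{2C_0+2},\qquad \sigma_1=\frac1{d(d+b+1)},
\]
and $C_0\geq 1$ is a constant, depending only on $d$, which is large enough
for the bounds $\ell^{C_0}$ below. Note that $\rho$ and $\eta$ tend to zero
faster than any power of $n$, and that $\eps$ tends to zero faster than any
power of $\eta$. From now on $m$ is assumed to be large. Constants $C,c>0$
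and the terms $o(m)$ are uniform in phases and in $E\in J$.

\subsection{Tangency of resonant branches}

We need the parametrization theorem of Yomdin and Gromov, with polynomial
dependence on the degree \cite[Theorem 1]{BN}. Consider a subset of a fixed
cube, defined by a bounded number of polynomial equations and inequalities of
degree at most $D\geq 2$. Then it is the union of $O(D^C)$ images of open
unit cubes under $C^1$ maps with uniformly bounded derivatives. The exponent
depends only on the dimension. In particular, the set has $O(D^C)$ connected
components.

For $|i|\le\ell$, approximate $v(\cdot+i\alpha)$ on $[0,1]^d$ within
$e^{-\ell}$ by a real polynomial of degree at most $\ell^2$. Replace the
diagonal entries of $H_x^{[-\ell,\ell]}$ by these polynomials, and let
$P(x,e)$ be the characteristic polynomial of the resulting Jacobi matrix. Its
eigenvalues are simple, so
\[
Z=\{(x,e)\in[0,1]^d\times\R:\ P(x,e)=0\}
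\]
is a disjoint union of $2\ell+1$ uniformly bounded analytic graphs. The
gradient of the graph through $(x,e)$ is $g(x,e)=-\nabla_xP/\partial_eP$.
Thus the conditions on $g$ that appear below are polynomial inequalities of
degree $O(\ell^3)$.

\begin{lemma}\label{sard}
\begin{enumerate}
\item For $\xi\in\R^d$ and $r>0$, the values of $e-\xi\cdot x$ on
$\{(x,e)\in Z:|g(x,e)-\xi|\le r\}$ lie in at most $\ell^{C_0}$ intervals of
length $Cr$.
\item For $y\in\R^d$, the set of $x$ for which there are
$(x,e),(x+y,e')\in Z$ with
\[
|e-e'|\le2\rho,\qquad |g(x,e)-g(x+y,e')|>\rho^{1/2}
\]
has measure at most $C\ell^{C_0}\rho^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is Yomdin's quantitative Sard argument. On $Z$ we have
$d(e-\xi\cdot x)=(g-\xi)\cdot dx$. So $e-\xi\cdot x$ varies by at most $Cr$
on each parametrized piece of the set.

(2) Some coordinate, say the $i$-th, of $g(x,e)-g(x+y,e')$ exceeds
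$(\rho/d)^{1/2}$ in absolute value. Restrict $x$ to a line parallel to the
$i$-th axis. The triples $(x,e,e')$ with this property and with
$|e-e'|\le2\rho$ form at most $\ell^{C_0}$ components. Each of them follows a
fixed pair of graphs over an interval. On that interval $e-e'$ is monotone,
with derivative larger than $(\rho/d)^{1/2}$ in absolute value. So the
interval has length at most $4(d\rho)^{1/2}$. Now apply Fubini's theorem.
\end{proof}

Let $x_j=x_j(\theta)\in[0,1)^d$ be the representative of $\theta+j\alpha$.
Let $\cG_m$ be the set of $\theta$ such that, for all $j,j'\in[-n,n]$ and all
$(x_j,e),(x_{j'},e')\in Z$,
\begin{align}
|e-e'|\le2\rho\quad&\Longrightarrow\quad
|g(x_j,e)-g(x_{j'},e')|\le\rho^{1/2},\label{g1}\\
\dist(e,J)\le\rho\quad&\Longrightarrow\quad|g(x_j,e)|>\rho^{1/4}.\label{g2}
\end{align}

\begin{lemma}\label{good}
We have $\mes(\T^d\smallsetminus\cG_m)=o(\eta)$.
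\end{lemma}

\begin{proof}
For given $j,j'$, the difference $x_{j'}-x_j$ takes at most $2^d$ values as
$\theta$ varies. By Lemma \ref{sard}(2), \eqref{g1} fails on a set of measure
at most $Cn^2\ell^{C_0}\rho^{1/2}$.

Small gradients are excluded as in \cite{GS2}. By Lemma \ref{sard}(1) with
$\xi=0$, there are at most $\ell^{C_0}$ energies in $J$ such that, whenever
\eqref{g2} fails, one of them is within $C\rho^{1/4}$ of
$\spec H_{x_j}^{[-\ell,\ell]}$. Apply Lemma \ref{green}(2) with
$r=\lfloor\ell^{\sigma/2}/5\rfloor$. It shows that \eqref{g2} fails on a set
of measure at most $Cn\ell^{C_0+1}\exp(-c\ell^{\sigma^2/2})$.
\end{proof}

\subsection{The hyperplanes}

A \emph{good pair} is a pair $(\theta,E)\in\cG_m\times J$. A \emph{quasimode}
for this pair is a real unit vector $\psi$ on $[-n,n]$ with
$\|(H_\theta^{[-n,n]}-E)\psi\|\le4\eps$.

\begin{prop}\label{planes}
For each good pair there are a set $S\subset[-n,n]$ and a linear form $\chi$
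on $\R^d$, of norm one, with the following properties.
\begin{enumerate}
\item Every quasimode satisfies $|\psi(j)|\le e^{-\gamma m/4}$ whenever
$\dist(j,S)>m$.
\item The numbers $\chi(x_j)$, $j\in S$, take at most $C\ell^{C_0}$ distinct
values.
\item If $n^K/2\le|j|\le2n^{K+1}$, $y\in j\alpha+\Z^d$ and $|y|\le1$, then
$|\chi(y)|\ge n^{-C}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $S_0$ be the set of $j\in[-n,n]$ for which there is $(x_j,E_j)\in Z$ with
$|E_j-E|\le\rho$. Let $S=S_0\cup\{n-\ell\le|j|\le n\}$.

If $j\in[-n,n]\smallsetminus S$, then $E$ is at distance at least
$\rho-e^{-\ell}\ge e^{-\ell^{\sigma/2}}$ from the spectrum of
$H_\theta^{[j-\ell,j+\ell]}$. By Lemma \ref{green}(1), a quasimode satisfies
\[
|\psi(j)|\le e^{-\gamma\ell/2}\max_\pm|\psi(j\pm(\ell+1))|+4\eps e^{\ell}.
\]
If $\dist(j,S)>m$, this can be iterated $\lfloor m/(\ell+1)\rfloor$ times,
which gives (1).

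If $S_0\ne\varnothing$, let $\xi=g(x_j,E_j)$ for one $j\in S_0$. By \eqref{g1}
and \eqref{g2}, we have $|g(x_j,E_j)-\xi|\le\rho^{1/2}$ for all $j\in S_0$,
and $|\xi|>\rho^{1/4}$. By Lemma \ref{sard}(1), $S_0$ splits into at most
$\ell^{C_0}$ classes such that, for $j,j'$ in the same class,
\begin{equation}\label{thin}
|\xi\cdot(x_j-x_{j'})|\le C\rho^{1/2}\le C\rho^{1/4}|\xi|.
\end{equation}
Let $Y$ be the set of all these differences $x_j-x_{j'}$. It is empty if
$S_0$ is.

For $y=j\alpha+p$ with $p\in\Z^d$, write $\hat y=(j,p)\in\Z^{d+1}$. Since
$\hat y-j(1,-\alpha)=(0,y)$, any $d$ such vectors satisfy
\[
\det(y_1,\dots,y_d)=\det((1,-\alpha),\hat y_1,\dots,\hat y_d)
=q_0+q\cdot\alpha.
\]
Here the entries of $(q_0,q)$ are, up to sign, the maximal minors of
$(\hat y_1,\dots,\hat y_d)$. So \eqref{dc} gives
\begin{equation}\label{det}
|\det(y_1,\dots,y_d)|\ge c\prod_{i}|\hat y_i|^{-b}
\quad\text{if }\hat y_1,\dots,\hat y_d\text{ are linearly independent.}
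\end{equation}

For $y\in Y$ we have $|y|\le\sqrt d$ and $|\hat y|\le Cn$. If $Y$ contained
$d$ independent vectors, their determinant would be at least $cn^{-bd}$ in
absolute value by \eqref{det}, and at most $C\rho^{1/4}$ by \eqref{thin}.
This is impossible. Hence $Y$ lies in the span of $d-1$ independent vectors
$y_1,\dots,y_{d-1}$, each taken from $Y$ or from the standard basis. Put
\[
V=|y_1\wedge\dots\wedge y_{d-1}|,\qquad
\chi(y)=V^{-1}\det(y_1,\dots,y_{d-1},y),
\]
with $V=1$ if $d=1$. Completing $y_1,\dots,y_{d-1}$ to a basis by a standard
vector and using \eqref{det}, we get $cn^{-b(d-1)}\le V\le C$. The form
$\chi$ has norm one and vanishes on $Y$. So $\chi(x_j)$ is constant on each
class, which gives (2).

Let $y$ be as in (3). Suppose that $\hat y=\sum c_i\hat y_i$. Then
$y=\sum c_iy_i$, so $|c_i|\le C/V$. This gives
$|j|\le Cn^{1+b(d-1)}<n^K/2$, a contradiction. Hence
$\hat y_1,\dots,\hat y_{d-1},\hat y$ are independent, and (3) follows from
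\eqref{det}.
\end{proof}

\subsection{Separation by trigonometric polynomials}

Fix a choice of $S$ and $\chi$ for each good pair. We say that $x\in\T^d$ is
\emph{clear} of the good pair $(\theta,E)$ if $|\chi(y)|\ge\eta^2$ whenever
\begin{equation}\label{near}
|y|\le1/m,\qquad x+y=\theta+j\alpha\ \text{ in }\T^d,\qquad|j|\le n.
\end{equation}
The points which are not clear of a given pair form a set of measure at most
$Cn\eta^2$.

\begin{lemma}\label{test}
Fix $R\ge1$. Suppose that $x$ is clear of each of at most $2R$ good pairs.
Then there is a real trigonometric polynomial $p$, with modes $|q|\le m^4$,
such that
\[
-e^{-m}\le p\le3,\qquad p(x)\ge e^{-o(m)},\qquad
\Big|\sum_{|j|\le n}\psi(j)^2p(\theta+j\alpha)\Big|\le e^{-cm}
\]
for each of these pairs $(\theta,E)$ and each of its quasimodes $\psi$.
\end{lemma}

\begin{proof}
We first count orbit points in a slab. By \eqref{dc} and the
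Erd\H os--Tur\'an--Koksma inequality, the discrepancy of
$(i\alpha)_{|i|\le m}$ is at most $C(X^{-1}+X^{d+b}/m)$ for every $X\ge1$.
Hence it is at most $Ch^d$, where $h=m^{-\sigma_1}$. The intersection of
$[-2,2]^d$ with a slab of width $2/m$ is covered by $Ch^{1-d}$ cubes of side
$h$. It therefore contains at most $Cm^{1-\sigma_1}$ points of
$\bigcup_{|i|\le m}(i\alpha+\Z^d)$.

For each of the pairs, let $\mathcal V$ be the set of values $\chi(y)$, where
$y$ satisfies \eqref{near} with $\dist(j,S)\le m$. Lift $x$ to $[0,1)^d$ and
write $j=j'+i$, with $j'\in S$ and $|i|\le m$. The point $z=y+x-x_{j'}$
belongs to $(i\alpha+\Z^d)\cap[-2,2]^d$, and
\[
\chi(y)=\chi(z)-\chi(x)+\chi(x_{j'})\in[-1/m,1/m].
\]
So for each value of $\chi(x_{j'})$, the point $z$ lies in a slab of width
$2/m$. By Proposition \ref{planes}(2), the sets $\mathcal V$ have altogether
$N\le C\ell^{C_0}m^{1-\sigma_1}$ elements. By the choice of $\vartheta$, we
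have $N\ln(1/\eta)=o(m)$.

Define
\[
F(y)=e^{-m^3|y|^2}\prod_{\text{pairs}}\ \prod_{a\in\mathcal V}(\chi(y)-a)^2,
\qquad \tilde F(x+y)=\sum_{z\in\Z^d}F(y+z).
\]
For $|y|\le1/m$ we have $0\le F\le1$. For $|y|>1/m$ we have
\[
0\le F(y)\le e^{-m^3|y|^2}(2|y|)^{2N}\le e^{-m^3|y|^2/2}.
\]
Thus the terms with $|y+z|>1/m$ contribute at most $Ce^{-m/2}$ to $\tilde F$,
and $0\le\tilde F\le2$. By construction,
$\tilde F(\theta+j\alpha)\le Ce^{-m/2}$ when $|j|\le n$ and
$\dist(j,S)\le m$. Together with Proposition \ref{planes}(1), this gives
$\sum\psi(j)^2\tilde F(\theta+j\alpha)\le e^{-cm}$. Since $x$ is clear of the
pairs,
\[
\tilde F(x)\ge F(0)\ge\eta^{4N}=e^{-o(m)}.
\]

Finally, $\tilde F$ extends to an entire function bounded by $e^{2m^3}$ on
$|\Im z|\le1$. So its Fourier truncation $p$ to $|q|\le m^4$ differs from it
by at most $e^{-m}$ on $\T^d$.
\end{proof}

\section{Elimination of double resonances: proof of Theorem \ref{loc}}
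\label{elim}

\subsection{Transversal resonances}

Fix integers $M$ and $R$, and let $n=m^M$ and $\eps=e^{-m^5}$ as before. The
following definition involves no assumption on the frequency or on the
Lyapunov exponent.

Given a frequency $\alpha'$, a potential $v'$ and $k\in\Z$, let
$\cT_{m,k}(\alpha',v')$ be the set of $(\theta_1,\dots,\theta_R)\in(\T^d)^R$
with the following property. There are real unit eigenvectors $\psi_i$ of
$H^{[-n,n]}_{\alpha',v',\theta_i}$ and $\psi'_i$ of
$H^{[-n,n]}_{\alpha',v',\theta_i+k\alpha'}$ such that
\begin{enumerate}
\item[(a)] for each $i$, the eigenvalues of $\psi_i$ and $\psi_i'$ differ by
at most $6\eps$;
\item[(b)] the functionals
\[
\mu_i(\phi)=\sum_{|j|\le n}\big(\psi_i(j)^2\phi(\theta_i+j\alpha')
-\psi_i'(j)^2\phi(\theta_i+(k+j)\alpha')\big)
\]
satisfy $|\det(\mu_i(\phi_{\nu_l}))_{i,l}|\ge e^{-m}$ for some
$\nu_1,\dots,\nu_R$ with $|q_{\nu_l}|\le m^4$.
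\end{enumerate}
This is a closed condition on $(\theta_1,\dots,\theta_R,v')$.

\begin{lemma}\label{prob}
Let $m$ be large in terms of $M,R,d,\delta$. For all $\alpha'$ and $k$, all
$u\in C^\omega_\delta$ and all $|\lambda|\ge1/M$,
\[
\int\mes\cT_{m,k}(\alpha',u+\lambda w)\,d\PP(w)\le\eps^{R-1}.
\]
\end{lemma}

\begin{proof}
By Fubini's theorem, it is enough to bound the probability that a given
$(\theta_1,\dots,\theta_R)$ belongs to $\cT_{m,k}$. Fix the positions of the
$2R$ eigenvalues in the ordered spectra, and the indices $\nu_1,\dots,\nu_R$.
There are at most $m^C$ choices. Condition on all the coefficients in
\eqref{w} except $a=(a_{\nu_1},\dots,a_{\nu_R})$.

The eigenvalues are simple, so the $R$ differences in (a) define an analytic
map $\Delta:[-1,1]^R\to\R^R$. By first order perturbation theory,
\[
\frac{\partial\Delta_i}{\partial a_{\nu_l}}
=\lambda e^{-(2\pi\delta+1)|q_{\nu_l}|}\mu_i(\phi_{\nu_l}).
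\]
So (b) implies $|\det D\Delta|\ge e^{-Cm^4}$.

Write $H_i(a)$ and $H_i'(a)$ for the two matrices attached to $\theta_i$.
They are affine in $a$. A regular preimage of $z\in\R^R$ under $\Delta$ gives
a nondegenerate solution $(a,E_1,\dots,E_R)$ of the $2R$ equations
\[
\det(E_i+z_i-H_i(a))=0,\qquad\det(E_i-H_i'(a))=0.
\]
These have degree at most $2n+1$. By B\'ezout's theorem, there are at most
$(2n+1)^{2R}$ regular preimages. By the change of variables formula, the
probability is at most
\[
m^C(2n+1)^{2R}e^{Cm^4}(12\eps)^R\le\eps^{R-1}.\qedhere
\]
\end{proof}

\subsection{Frequent resonances are transversal}

We return to the setting of Section \ref{geo}. Let $\cR_{m,k}$ be the closed
set of $\theta$ for which some $E\in J$ is within $2\eps$ of both
$\spec H_\theta^{[-n,n]}$ and $\spec H_{\theta+k\alpha}^{[-n,n]}$.

\begin{prop}\label{trans}
Fix $R$ and let $m$ be large. Suppose that $n^K\le|k|\le n^{K+1}$ and
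$\mes\cR_{m,k}\ge\eta$. Then $\mes\cT_{m,k}(\alpha',v')>\eps$ whenever
$|\alpha'-\alpha|+\sup_{\T^d}|v'-v|\le\eps^{3/2}$.
\end{prop}

\begin{proof}
Suppose that $\cT=\cT_{m,k}(\alpha',v')$ has measure at most $\eps$. Let
$\tau_i(\theta_1,\dots,\theta_i)$ be the measure of the section of $\cT$ with
the first $i$ coordinates fixed. Thus $\tau_0=\mes\cT$, and $\tau_R$ is the
indicator function of $\cT$.

We choose phases $\theta_i$ and energies $E_i$ successively. At step $i$,
consider the $\theta\in\cR_{m,k}$ such that
\begin{itemize}
\item $\theta$ and $\theta+k\alpha$ belong to $\cG_m$;
\item all points $\theta+j\alpha$, $|j|\le n$, are clear of the pairs
$(\theta_l,E_l)$ and $(\theta_l+k\alpha,E_l)$, $l<i$.
\end{itemize}
By Lemma \ref{good}, they form a set of measure at least
$\eta-o(\eta)-Cn^2\eta^2\ge\eta/2$. Choose $\theta_i$ in this set with
$\tau_i\le2\tau_{i-1}/\eta$. Let $E_i$ be an energy as in the definition of
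$\cR_{m,k}$. At the end we have $\tau_R\le(2/\eta)^R\eps<1$, so
$(\theta_1,\dots,\theta_R)\notin\cT$. We now show that, on the contrary, (a)
and (b) hold.

Passing from $(\alpha,v)$ to $(\alpha',v')$ changes each of the $2R$ matrices
by at most $Cn^{K+1}\eps^{3/2}\le\eps$ in norm. So the perturbed matrices
have unit eigenvectors $\psi_i,\psi_i'$ with eigenvalues within $3\eps$ of
$E_i$. This gives (a). Moreover, $\psi_i$ and $\psi_i'$ are quasimodes for
the good pairs $(\theta_i,E_i)$ and $(\theta_i+k\alpha,E_i)$.

For each $l$, choose $j_l$ with $\psi_l(j_l)^2\ge1/(2n+1)$. The point
$\theta_l+j_l\alpha$ is clear of the $2l-2$ earlier pairs, by the choice of
$\theta_l$. It is also clear of $(\theta_l+k\alpha,E_l)$. Indeed, the vectors
$y$ in \eqref{near} then belong to $(k+j-j_l)\alpha+\Z^d$, and Proposition
\ref{planes}(3) gives $|\chi(y)|\ge n^{-C}\ge\eta^2$.

Let $p_l$ be given by Lemma \ref{test} for this point and these $2l-1$ pairs.
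Replacing $\alpha'$ by $\alpha$ in the arguments of $p_l$ changes
$\mu_i(p_l)$ by at most $\eps$. Using $p_l\ge-e^{-m}$ for the diagonal
entries, we obtain
\[
\mu_l(p_l)\ge e^{-o(m)},\qquad|\mu_i(p_l)|\le3e^{-cm}\ \ (i<l),
\qquad|\mu_i(p_l)|\le6\ \ (\text{all }i,l).
\]
In the expansion of $\det(\mu_i(p_l))$, every term other than the diagonal
one contains an entry with $i<l$. Hence the determinant is at least
$e^{-o(m)}$. Each $p_l$ is a combination, with coefficients at most $6$ in
absolute value, of the at most $m^C$ functions $\phi_\nu$ with
$|q_\nu|\le m^4$. The Cauchy--Binet formula now gives (b).
\end{proof}

\subsection{All parameters at once}

\begin{prop}\label{rare}
Let $\R^s\ni t\mapsto u_t\in C^\omega_\delta$ be locally Lipschitz. The
following holds for $\PP$-almost every $w$. Let $v=u_t+\lambda w$ with
$\lambda\ne0$, let $\alpha$ be Diophantine, and let $J\subset\{L>0\}$ be a
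compact interval. Then there is $M\ge\max\{K+1,10/\sigma\}$ such that, for
all large $m$,
\begin{equation}\label{nr}
\mes\cR_{m,k}<\eta\qquad\text{for }n^K\le|k|\le n^{K+1}.
\end{equation}
\end{prop}

\begin{proof}
Let $R=2(d+s)+6$. For each $M$ and $m$, choose an $\eps^2$-net in the set
\[
\{(\alpha,t,\lambda):\ \alpha\in[0,1]^d,\ |t|\le M,\ 1/M\le|\lambda|\le M\},
\]
with at most $C\eps^{-2(d+s+1)}$ points. For large $m$, there are fewer than
$\eps^{-1}$ integers with $|k|\le n^M$. Consider the event that
\[
\mes\cT_{m,k}(\alpha',u_{t'}+\lambda'w)>\eps
\]
for some such $k$ and some point $(\alpha',t',\lambda')$ of the net. By Lemma
\ref{prob} and Markov's inequality, its probability is at most
\[
C\eps^{-2(d+s+1)}\eps^{-1}\eps^{R-2}=C\eps.
\]
By the Borel--Cantelli lemma, for almost every $w$ and every $M$, the event
occurs for only finitely many $m$.

Fix such a $w$. Given $\alpha,t,\lambda$ and $J$, choose
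$M\ge\max\{K+1,10/\sigma\}$ so large that $(\alpha,t,\lambda)$ lies in the
set above. For large $m$, the nearest point of the net gives a pair
$(\alpha',v')$ within $C\eps^2\le\eps^{3/2}$ of $(\alpha,v)$. Proposition
\ref{trans} then yields \eqref{nr}.
\end{proof}

\subsection{Proof of Theorem \ref{loc}}

Let $\cX$ be the set of potentials for which the conclusion of the theorem
fails for some Diophantine frequency. The open set $\{L>0\}$ is a countable
union of compact intervals. So by Proposition \ref{rare}, it is enough to
deduce from \eqref{nr} both assertions for energies in $J$. This part of the
argument follows \cite{BG}.

Define $\cR'_{m,k}$ like $\cR_{m,k}$, with $\eps$ in place of $2\eps$, and let
\[
\Theta=\limsup_{m\to\infty}\bigcup_{n^K\le|k|\le n^{K+1}}\cR'_{m,k}.
\]
To bound its dimension, approximate the diagonal entries of the two matrices
within $\eps/2$ on $[0,1]^d$ by polynomials of degree at most $m^6$. Define a
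resonant set for the new matrices with the threshold $3\eps/2$. It lies
between $\cR'_{m,k}$ and $\cR_{m,k}$. It is the projection of a set in $d+3$
variables (the phase, the energy and two eigenvalues), so it is semialgebraic
of degree at most $m^C$ \cite[Chapter 9]{B}.

A semialgebraic subset of $[0,1]^d$ of degree $D$ and measure less than $r^d$
is covered by $D^Cr^{1-d}$ balls of radius $r$ \cite[Corollary 9.6]{B}. Hence
the $m$-th union in the definition of $\Theta$ is covered by $m^Cr^{1-d}$
balls of radius $r=\eta^{1/d}$. Since $\sum_m m^C\eta^\varsigma<\infty$ for
every $\varsigma>0$, the Hausdorff dimension of $\Theta$ is at most $d-1$.

Let $\theta\notin\Theta$, and let $u$ be a generalized eigenfunction with
energy $E\in J$. Fix a small $\varsigma>0$. We have
$\eps\ge e^{-n^{\sigma/2}}$, because $M\ge10/\sigma$. So if
$\dist(E,\spec H_{\theta+k\alpha}^{[-n,n]})>\eps$, Lemma \ref{green}(1) gives
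\begin{equation}\label{step}
|u(k)|+|u(k+1)|\le e^{-(L(E)-\varsigma)(n+1)}\max_\pm|u(k\pm(n+1))|.
\end{equation}
For $k=0$ this can happen for only finitely many $m$, since $u$ is nonzero
and polynomially bounded. Thus $E$ is within $\eps$ of
$\spec H_\theta^{[-n,n]}$ for all large $m$. As $\theta\notin\Theta$, it
follows that \eqref{step} holds for all large $m$ and all
$n^K\le|k|\le n^{K+1}$.

Given a large $N$, take the largest $m$ with $n^K\le\varsigma N$. Then
$2N\le n^{K+1}$. Starting at $k=\pm N$, we can iterate \eqref{step}
$\lfloor(1-\varsigma)N/(n+1)\rfloor$ times, and we get
\[
|u(\pm N)|\le e^{-(L(E)-\varsigma)(1-\varsigma)N+o(N)}.
\]
This is the upper bound in (1). The lower bound follows from \eqref{upper},
because the transfer matrices have determinant one. By Schnol's theorem, the
spectral measures are carried by the energies which admit a generalized
eigenfunction. So they are pure point on $J$, and (1) is proved.

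For (2), given a large $|k|$, take the largest $m$ with $n^K\le|k|$. Let
$\theta\notin\Theta\cup\cR_{m,k}$. Each eigenfunction with eigenvalue in $J$
satisfies \eqref{step} at the site $0$ or at the site $k$. Sum over an
orthonormal basis of such eigenfunctions. The Cauchy--Schwarz and Bessel
inequalities give
\[
\sum_u|u(0)u(k)|\le4e^{-\gamma n/2}.
\]
So the integral in (2) is at most $4e^{-\gamma n/2}+\eta\le e^{-|k|^c}$.\qed

\section{Independence of the jets of the Lyapunov function: proof of Theorem
\ref{crit}}\label{jets}

In this section $d=1$. We use the following results of \cite{A1}
(Proposition 4, Corollary 7, Theorem 8 and \S4). For each $j\ge1$ there is a
$C^\infty$ function $\cL_j(\alpha,v,E)$, analytic in $E$, on an open subset
of $\R\times C^\omega_\delta\times\R$. Its domain contains all points with
irrational $\alpha$ and acceleration $j$. At such a point:
\begin{itemize}
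\item $\cL_j=L$ and $D_v\cL_j\ne0$;
\item for small $y>0$, the cocycles $A(\cdot\pm iy)$ are uniformly
hyperbolic, and $\cL_j=L(E,y)-2\pi jy$ in a neighborhood of the point.
\end{itemize}

Fix a critical energy $E_0$ of acceleration $j$ for $(\alpha,v)$, and such a
$y$. By uniform hyperbolicity, the symmetric matrix $G_z=(H_z-E)^{-1}$ exists
for $\Im z=\pm y$ and complex $E$ near $E_0$, and it is holomorphic in $E$.
For real $E$, the formula of \cite[\S4]{A1} for the derivative reads
\begin{equation}\label{der}
D_v\cL_j\cdot\phi=\Re\int_\T\phi(x+iy)\,G_{x+iy}(0,0)\,dx.
\end{equation}

\begin{lemma}\label{indep}
At $(\alpha,v,E_0)$, the differentials $D_v\partial_E^r\cL_j$, $r\ge0$,
restricted to trigonometric polynomials, span an infinite dimensional space.
\end{lemma}

\begin{proof}
We use the recursion for the Green function which generates the Toda
hierarchy (see \cite{T}). Let $(Tf)(z)=f(z+\alpha)$. Wherever $G_z$ exists,
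the functions $h(z)=G_z(0,0)$ and $\kappa(z)=G_z(0,1)-\frac12$ satisfy
\begin{equation}\label{toda}
(1+T^{-1})\kappa=(E-v)h,\qquad(T-T^{-1})h=(E-v)(1-T^{-1})\kappa.
\end{equation}
The first equation is the $(0,0)$ entry of $(H_z-E)G_z=1$. The second is the
difference of the $(0,1)$ and $(0,-1)$ entries.

Let $\cO$ be the space of periodic holomorphic functions on $|\Im z|<\delta$,
with locally uniform convergence, and let $\cO'$ be its dual. Elements of
$\cO'$ are determined by their Fourier coefficients. Integration over $\T$
embeds $\cO$ in $\cO'$, and both $T$ and multiplication by $v$ extend to
$\cO'$. Define $\Psi_E=(h_E,\kappa_E)\in\cO'\times\cO'$ by
\[
\Psi_E(\phi)=\sum_\pm\int_\T\phi(x\pm iy)\,
\big(G_{x\pm iy}(0,0),\ G_{x\pm iy}(0,1)-\tfrac12\big)\,dx.
\]
This is a solution of \eqref{toda}. For real $E$ and real $\phi$, the two
integrals are complex conjugates. So \eqref{der} gives
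$h_E(\phi)=2D_v\cL_j\cdot\phi$. In particular $h_E\ne0$ near $E_0$.

Suppose that the lemma fails. By Taylor expansion, the $h_E$ with $E$ near
$E_0$ lie in a finite dimensional space. Since $\alpha$ is irrational,
$1+T^{-1}$ is injective. So by the first equation in \eqref{toda}, all
$\Psi_E$ lie in a finite dimensional space $W$. Write \eqref{toda} as
$\cA\Psi=E\cB\Psi$, where
\[
\cB(h,\kappa)=(h,(1-T^{-1})\kappa)
\]
and $\cA$ does not depend on $E$. The restriction of $\cA-E\cB$ to $W$ has a
nontrivial kernel for all $E$ near $E_0$. Hence it has one over the field
$\C(E)$. Thus \eqref{toda} has a solution $\Pi(E)$ which is polynomial in
$E$. Dividing by a power of $E-E_0$, we may assume that $\Pi(E_0)\ne0$.

We claim that $\Pi$ has coefficients in $\cO\times\cO$. For large $|E|$,
$G_z$ exists on the whole strip. Its Neumann series gives a solution
$\Gamma(E)=(0,-\frac12)+O(1/E)$ of \eqref{toda}, with coefficients in
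$\cO\times\cO$. The leading coefficient of any formal solution
$\sum_{i\le r}\Pi_iE^i$ lies in $\ker\cB=\C\cdot(0,1)$. So we can cancel the
coefficients of $\Pi$ one at a time, starting from the top, by subtracting
scalar multiples of $E^i\Gamma$. Each coefficient of $\Pi$ is therefore a
finite combination of coefficients of $\Gamma$, as claimed.

We have found a nonzero solution $(h,\kappa)\in\cO\times\cO$ of \eqref{toda}
at $E=E_0$. Taking its real or imaginary part, we may assume that it is real
on $\T$. The equations \eqref{toda} say exactly that
\[
X(z+\alpha)A(z)=A(z)X(z),\qquad
X(z)=\begin{pmatrix}\kappa(z-\alpha)&-h(z)\\
h(z-\alpha)&-\kappa(z-\alpha)\end{pmatrix}.
\]
Hence $\det X$ is a real constant. On $\Im z=y$, the bounded matrix $X$
preserves the stable and unstable directions, so it is diagonalizable. It is
traceless and not identically zero, so $\det X\ne0$. Its eigenlines are thus
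holomorphic, transverse and invariant under the cocycle. It follows that, for
small $y'$, $L(E_0,y')$ is the absolute value of the mean of $\ln|\mu|$ over
$\Im z=y'$. Here $\mu$ is the multiplier of the cocycle along one eigenline.

If $\det X>0$, this eigenline is spanned on $\T$ by $(\mu(x),1)$, with
$\mu(x)$ nowhere real; the form of $A$ shows that this $\mu$ is the
multiplier. If $\det X<0$, the eigenline is real. It is then spanned by a
nonvanishing real analytic vector of period $2$, and $\mu$ is real and
nonzero on $\R$. In both cases $\mu$ has a periodic holomorphic logarithm
near the real axis. So $L(E_0,y')$ is constant for small $y'$. This
contradicts $j\ge1$.
\end{proof}

We can now prove Theorem \ref{crit}. Fix a locally Lipschitz family $u_t$,
$t\in\R^s$. Let $\mathcal Z_j$ be the set of $(\alpha,t,\lambda,E,w)$, with
$\alpha$ irrational, $\lambda\ne0$ and $w\in\operatorname{supp}\PP$, such that
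\begin{itemize}
\item $E$ is a critical energy of acceleration $j$ for
$(\alpha,u_t+\lambda w)$;
\item $\partial_E^r\cL_j(\alpha,u_t+\lambda w,E)=0$ for all $r\ge0$.
\end{itemize}
Suppose that $(\alpha,u_t+\lambda w)$ has uncountably many critical energies.
Then for some $j$, those of acceleration $j$ accumulate at one of them. They
are zeros of $\cL_j$, which is analytic in $E$, so we obtain a point of
$\mathcal Z_j$. It remains to show that the projection of $\mathcal Z_j$ to
the variable $w$ is $\PP$-null. By separability, it is enough to do this near
each point of $\mathcal Z_j$.

Let $R=s+4$. By Lemma \ref{indep}, we can choose a map
$F=(\partial_E^{r_1}\cL_j,\dots,\partial_E^{r_R}\cL_j)$ and basis functions
$\phi_{\nu_1},\dots,\phi_{\nu_R}$ such that, at the given point, $D_vF$ is
invertible on their span $U$. Let $\mathcal N$ be the zero set of
$F(\alpha,u_t+\lambda w,E)$ in a small compact neighborhood of that point. It
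contains the part of $\mathcal Z_j$ in this neighborhood. Since $F$ is $C^1$
and $\lambda$ stays away from zero, any two points of $\mathcal N$ with
$w-w'\in U$ satisfy
\[
\|w-w'\|\le C\,|(\alpha,t,\lambda,E)-(\alpha',t',\lambda',E')|.
\]
So the projection of $\mathcal N$ is a compact set which meets each translate
of $U$ in a Lipschitz image of a subset of $\R^{s+3}$. Such an image has zero
$R$-dimensional measure. By Fubini's theorem, the projection is
$\PP$-null.\qed

\end{document}
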